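\documentclass[amsmath,amssymb]{revtex4}
\newcommand{\im}{\mathrm{Im}\,}
\newcommand{\re}{\mathrm{Re}\,}
\begin{document}

\title{Bound States Around Black Holes for Arbitrary Masses}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A massive field can be trapped around a black hole in states which either leak through
the horizon or feed on its rotation. We prove that, around a Schwarzschild or subextremal
Kerr black hole, every partial wave of a scalar field of any mass $\mu>0$ has an infinite
series of such states. Their widths are fixed by the greybody factor at the threshold
$\omega=\mu$. The same construction shows that every rotating Kerr--Newman black hole,
extremal or not, has exponentially growing modes for every $\mu>0$. For subextremal Kerr
black holes we also count the growing states exactly, which gives a necessary and
sufficient condition for their existence at each azimuthal number.
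\end{abstract}

\maketitle

\section{Introduction}

A black hole binds massive particles as a nucleus binds electrons, with one important
difference: the horizon exchanges energy with the field. The bound states therefore have
complex frequencies. They decay around a static hole, and they may grow around a rotating
one. The spectrum of these states thus bears both on absorption by black holes and on
their stability.

The subject of this article is the existence and the number of these states when no
parameter is small. Grain and Barrau \cite{GB} studied the Schwarzschild case at the WKB
order. They found two critical masses $\mu_-(\ell)<\mu_+(\ell)$, with infinitely many
orbiting states below $\mu_-$, finitely many between $\mu_-$ and $\mu_+$, and no potential
well above $\mu_+$. Approximate and numerical spectra, including rotation, are given in
\cite{DDR,ZE,Det,Dolan,Hod15,BCST}. On the rigorous side, Pach\'on \cite{Pachon} has
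located the Schwarzschild resonances in the limit $M\mu\to0$, and quasimodes with large
$\ell$ were built in \cite{SRV}. For spherical holes and any mass, Pasqualotto,
Shlapentokh-Rothman and Van de Moortel \cite{PSV}, following the heuristics of \cite{KT},
obtained the resolvent at real frequencies near threshold. Its denominator is the
real-frequency counterpart of our quantization condition, and their work is the closest
precursor of Section II.

For rotating holes, the reference result is due to Shlapentokh-Rothman \cite{SR}. By
perturbing stationary ``clouds'' \cite{Hod12,HR}, he proved that a subextremal Kerr hole has
growing modes for an open family of masses. This family consists of intervals of unknown
length accumulating at $m\Omega$, where $m$ is the azimuthal number and $\Omega$ the
angular velocity of the horizon. He conjectured that a whole interval
$(m\Omega,m\Omega+\varepsilon)$ is unstable, and left the extremal case open. In the other
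direction, Beyer \cite{Beyer} proved stability for $\mu\geq m\Omega\sqrt{1+2M/r_+}$. Hod
\cite{Hod16} bounded the mass of the clouds and, taking them to mark the onset of the
instability, inferred a stronger bound. To our knowledge, neither instability for all
masses nor the exact unstable range has been proved before.

In Section II, we derive an exact quantization condition and show that it has infinitely
many solutions for any mass. In Section III, we deduce that all rotating holes are
unstable and determine the number of growing states of a subextremal Kerr hole. This
proves the conjecture of \cite{SR}. Section IV lists what remains open. The field is a
linear test field throughout, and $G=c=\hbar=1$.

\section{Bound states near the mass threshold}

\subsection{Conditions at the horizon and at infinity}

Consider a Kerr black hole with $0\leq a\leq M$, and set
\begin{equation}
\Delta=r^2-2Mr+a^2=(r-r_+)(r-r_-),\quad d=r_+-r_-,\quad \rho^2=r^2+a^2\cos^2\theta,\quad
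\Omega=\frac{a}{r_+^2+a^2},\quad \omega_c=m\Omega .
\end{equation}
For $\Phi=e^{-i\omega t}u$ with $u\propto e^{im\varphi}$, the Klein--Gordon equation is
\begin{equation}
P(\omega)u\equiv-\partial_r(\Delta\partial_ru)-\nabla_S^2u+(\kappa^2\rho^2-G_\omega)u=0,
\label{P}
\end{equation}
where $\nabla_S^2$ is the Laplacian of the unit sphere and
\begin{equation}
\kappa^2=\mu^2-\omega^2,\qquad K=\omega(r^2+a^2)-am,\qquad
G_\omega=\frac{K^2}{\Delta}-\omega^2(r^2+a^2)+2am\omega .
\end{equation}
Let $u=R(r)S(\theta,\varphi)$, where $S$ is an eigenfunction of
$\mathcal A=-\nabla_S^2+a^2\kappa^2\cos^2\theta$ with eigenvalue $\lambda$. Then
\begin{equation}
(\Delta R')'+(G_\omega-\kappa^2r^2-\lambda)R=0 .
\label{rad}
\end{equation}
Near $\omega=\mu$, the partial wave $\ell\geq|m|$ is the branch with $\lambda=\ell(\ell+1)$
at $\kappa=0$. This eigenvalue is simple, so it is analytic in $\kappa^2$ and real for real
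$\omega$. The function $y=\sqrt\Delta\,R$ obeys
\begin{equation}
y''+(p^2+W)y=0,\qquad p^2=\frac{2Z}{r}-\kappa^2,\qquad Z=M(\mu^2-2\kappa^2),
\label{y}
\end{equation}
where $r^2W$ is analytic in $1/r$ and $\kappa^2$ for $r_+<|r|\leq\infty$ and small $\kappa^2$.

We shall use the following classical theorem (\cite{Olver}, Chap.~7, \S2). Let
$y''+f_1y'+f_0y=0$ have coefficients analytic at $z=\infty$, and let the roots
$\alpha_1,\alpha_2$ of $\alpha^2+f_1(\infty)\alpha+f_0(\infty)=0$ be distinct. Then there is a
unique solution with an expansion $e^{\alpha_1z}z^{\beta_1}(1+O(1/z))$ in closed subsectors
of $|\arg[(\alpha_2-\alpha_1)z]|<3\pi/2$. The expansion can be differentiated, and the
solution depends analytically on analytic parameters. We call this the sector theorem.

At infinity, for $\re\kappa>0$, it provides the decaying solution
\begin{equation}
y_0\sim e^{-\kappa r}r^{\nu},\qquad \nu=Z/\kappa,\qquad |\arg(\kappa r)|<3\pi/2 .
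\label{y0}
\end{equation}
At the horizon, put $K_+=K(r_+)=(r_+^2+a^2)(\omega-\omega_c)$. The ingoing solution, which
makes $\Phi$ smooth on the future horizon, is
\begin{equation}
R_H=\exp\Big(-i\int^r\frac{K}{\Delta}\,dr\Big)f(r),\qquad f\ \text{smooth},\quad f(r_+)=1 .
\label{RH}
\end{equation}
For $d>0$ this is a Frobenius series. For $d=0$ and $K_+\neq0$ it is given by the sector
theorem in the variable $1/(r-r_+)$, and it is the solution which decays on the ray
$iK_+/(r-r_+)<0$. In both cases it is analytic in $\omega$ near $\mu$.

A \emph{bound state} is a frequency with $\re\kappa>0$ at which $y_H=\sqrt\Delta\,R_H$ is
proportional to $y_0$. If $\im\omega>0$, it is a smooth solution of finite energy which
grows exponentially in time. For $\omega>\mu$, the greybody factor $T(\omega)$ is one minus
the ratio of the outgoing and incoming fluxes of $y_H$ at infinity. The rest of this
section establishes the following statement.

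\medskip\noindent{\bf Result 1.} {\it Let $0\leq a\leq M$, $\mu>0$ and $\ell\geq|m|$,
excluding only the case where both $a=M$ and $\mu=\omega_c$. The limit
$T=\lim_{\omega\downarrow\mu}T(\omega)$ exists, satisfies $-\infty<T<1$, and has the sign of
$\mu-\omega_c$. There is a complex number $\delta$ such that, for every large integer $n$,
there is a bound state with
\begin{equation}
\omega_n=\mu-\frac{M^2\mu^3}{2(n+\delta)^2}+O(n^{-4}),\qquad
\im\delta=\frac1{4\pi}\ln(1-T).
\label{spec}
\end{equation}
These states grow if $\mu\leq\omega_c$ and decay if $\mu>\omega_c$.}

\subsection{An exact quantization condition}

The turning point of $p^2$ recedes to infinity as $\omega\to\mu$. We avoid it by working
on the complex rays
\begin{equation}
\Gamma_\pm:\quad r=r_0+s\,e^{\pm3\pi i/4},\qquad s\geq0,\qquad r_0=3r_+ .
\end{equation}
We call $\kappa^2$ admissible if it is small and either $|\arg\kappa^2|\leq\pi/8$ or
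$\kappa^2\leq0$. Below, $C$ and $c$ are positive constants independent of $\kappa$. The root
$p$ is taken near the positive axis at $r_0$, and $\xi=\int_0^rp\,dr$.

On $\Gamma_+$, the term $2Z/r$ dominates $p^2$ for $s\leq\sqrt2\,r_0$. For larger $s$, its
argument lies in $[-3\pi/4,-\pi/2]$ up to a small error, while that of $-\kappa^2$ is $0$ or
lies in $[-9\pi/8,-7\pi/8]$. The two terms of $p^2$ therefore never cancel, and
$-9\pi/16\leq\arg p\leq0$ up to a small error. With the mirror statement on $\Gamma_-$, this gives
\begin{equation}
|p|^2\geq c\,(|r|^{-1}+|\kappa|^2),\qquad \pm\im\Big(p\frac{dr}{ds}\Big)\geq c|p|
\qquad\text{on }\Gamma_\pm .
\label{prog}
\end{equation}
Let $F=W/p+p^{-1/2}(p^{-1/2})''$. By variation of constants,
$y_\pm=p^{-1/2}e^{\pm i\xi}h_\pm$ solves (\ref{y}) if
\begin{equation}
h_\pm(r)=1+\int_r^\infty N_\pm(r,r')h_\pm(r')\,dr',\qquad
N_\pm=\pm\frac1{2i}\Big[1-e^{\pm2i(\xi(r')-\xi(r))}\Big]F(r'),
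\label{volt}
\end{equation}
the integral running along $\Gamma_\pm$. In that case
$dh_\pm/d\xi=\int_r^\infty e^{\pm2i(\xi(r')-\xi(r))}Fh_\pm\,dr'$.

The first bound in (\ref{prog}) gives $|F|\leq C|r|^{-3/2}$,
$|\partial_{\kappa^2}F|\leq C|r|^{-1/2}$ and $|\partial_{\kappa^2}p|\leq C|r||p|$. Put
$X=\int_r^{r'}|p|\,ds$. By the second bound, the exponential in (\ref{volt}) has modulus at
most $e^{-2cX}$, and its derivative in $\kappa^2$ is at most $C|r'|Xe^{-2cX}\leq C|r'|$. Hence
\begin{equation}
|N_\pm|\leq C|r'|^{-3/2},\qquad
\big|N_\pm-N_\pm|_{\kappa=0}\big|\leq C|r'|^{-3/2}\min(1,|\kappa^2r'|).
\end{equation}
The first estimate makes the Volterra series converge uniformly. The second integrates to
$O(|\kappa|)$. The same estimates hold for the kernel of $dh_\pm/d\xi$. By Gronwall's
inequality, $y_\pm(r_0)$ and $y_\pm'(r_0)$ differ from their threshold values by
$O(|\kappa|)$. They are analytic for $|\arg\kappa^2|<\pi/8$.

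For real $\omega$ we have $y_-=\overline{y_+}$ on the real axis, and
$I=\im(\overline{y_+}\,y_+')$ does not depend on $r$. For $\omega\geq\mu$, the solution $y_\pm$
decays along $\Gamma_\pm$. The sector theorem, applied in the variable $\sqrt r$ when
$\omega=\mu$, then shows that $y_\pm\sim p^{-1/2}e^{\pm i\xi}$ throughout
$0\leq\pm\arg r\leq3\pi/4$. These are thus the outgoing and incoming waves, and $I=1$. By
continuity, $y_+$ and $y_-$ are independent for all admissible $\kappa^2$, and
$I=1+O(\kappa)$ below threshold. We can therefore write
\begin{equation}
y_H=A_+y_++A_-y_-,\qquad A_\pm(\omega)=A_\pm(\mu)+O(|\kappa|).
\label{A}
\end{equation}
For real $\omega$, the flux $\im(\overline{y_H}\,y_H')$ is constant, and (\ref{RH}) shows that
it equals $-K_+$. Thus
\begin{equation}
I\,(|A_-|^2-|A_+|^2)=K_+,\qquad T(\omega)=1-\Big|\frac{A_+}{A_-}\Big|^2=\frac{K_+}{I|A_-|^2}.
\label{flux}
\end{equation}
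We use the second formula to define $T(\omega)$ below threshold as well.

Now let $\kappa\neq0$ with $|\arg\kappa^2|<\pi/8$, and put $\zeta=\kappa^2r/2Z$. Then
\begin{equation}
\xi=2\nu\int_0^\zeta\sqrt{\frac{1-z}{z}}\,dz,
\end{equation}
and the integral from $0$ to $1$ equals $\pi/2$. Along $\Gamma_\pm$, the variable $\zeta$ goes
to infinity in the upper or lower half-plane, so that
\begin{equation}
p\to\mp i\kappa,\qquad \pm i\xi=\pm i\pi\nu+\kappa r-\nu\ln(4\zeta)-\nu+o(1).
\end{equation}
It follows that $y_\pm\sim c_\pm e^{\kappa r}r^{-\nu}$ on $\Gamma_\pm$, with
$c_+/c_-=i\,e^{2\pi i\nu}$. The expansion (\ref{y0}) holds at the end of both rays, where
the Wronskians can be evaluated: $y_0y_\pm'-y_0'y_\pm=2\kappa c_\pm$. A bound state therefore
occurs if and only if $A_+c_++A_-c_-=0$, that is,
\begin{equation}
e^{2\pi i\nu}A_+(\omega)=i\,A_-(\omega).
\label{quant}
\end{equation}
No approximation has been made in this condition.

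\subsection{Reflection at threshold}

To solve (\ref{quant}), we need to know that neither $A_+(\mu)$ nor $A_-(\mu)$ vanishes.
Flux conservation excludes only one of the two possibilities. We exclude the other with a
Laplace transform, adapting to the threshold the idea behind the mode stability proofs
for massless fields \cite{Whiting,SR2,TdC}.

Suppose that, at $\omega=\mu$, the solution $y_H$ is a multiple of $y_\epsilon$ with
$\epsilon=\pm1$. Then $\epsilon K_+<0$ by (\ref{flux}). Put $x=r-r_+$ and
$k=K-\mu\Delta=K_++k_1x$, where $k_1=2M\mu$. Equation (\ref{rad}) becomes
\begin{equation}
(\Delta R')'+\Big(\frac{k^2}{\Delta}+bx-c_0\Big)R=0,\qquad b=2M\mu^2>0,
\end{equation}
with $c_0$ real. Write $R_H=\exp(i\int k\,dr/\Delta)\,g$, and continue $g$ to the half-line
$x=i\epsilon s$, $s>0$. As a function of $s$, it obeys
\begin{equation}
\big((s^2-i\epsilon ds)\,g'\big)'+(2\epsilon K_++2ik_1s)\,g'+(ik_1+i\epsilon bs-c_0)\,g=0 .
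\label{g}
\end{equation}
As $s\to\infty$, both $g$ and $g'$ are $O(e^{-c\sqrt s})$, because
$y_\epsilon\propto r^{1/4}e^{i\epsilon\sqrt{8Zr}}$ asymptotically. As $s\to0$, (\ref{RH}) shows
that $g$ is $s^{-2iK_+/d}$ times an analytic function if $d>0$. If $d=0$, then $g$ and $g'$
vanish like $e^{2\epsilon K_+/s}$ times a power. In both cases $g$ is bounded, and
\begin{equation}
(s^2-i\epsilon ds)\,g'+2\epsilon K_+g\to0\qquad(s\to0).
\label{bt}
\end{equation}

The transform $\hat g(\tau)=\int_0^\infty e^{-\tau s}g\,ds$ is thus smooth for $\tau\geq0$, with
$\hat g=O(\tau^{-1})$ and $\hat g'=O(\tau^{-2})$ at infinity. Multiply (\ref{g}) by
$e^{-\tau s}$ and integrate by parts. The boundary terms vanish by (\ref{bt}), leaving
\begin{equation}
(\tau^2\hat g')'+i\beta\hat g'+\tfrac i2\beta'\hat g+(2\epsilon K_+\tau-c_0)\hat g=0,\qquad
\beta=\epsilon d\tau^2-2k_1\tau-\epsilon b .
\label{ghat}
\end{equation}
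Since $\beta$ and the last coefficient are real, the current
$J=\tau^2\im(\overline{\hat g}\,\hat g')+\frac12\beta|\hat g|^2$ is constant. Its values at the
two ends are
\begin{equation}
\epsilon J=-\frac b2|\hat g(0)|^2,\qquad
\epsilon J=\lim_{\tau\to\infty}\frac d2\,\tau^2|\hat g|^2\geq0 .
\end{equation}
Hence $\hat g(0)=0$. By the sector theorem in the variable $1/\tau$, equation (\ref{ghat})
has a basis of solutions behaving as $1$ and $\tau^{2ik_1}e^{-i\epsilon b/\tau}$ when
$\tau\to0$. No nontrivial combination of them tends to zero. So $\hat g\equiv0$ and
$g\equiv0$, a contradiction. We conclude that
\begin{equation}
A_+(\mu)\neq0,\qquad A_-(\mu)\neq0 .
\label{nonzero}
\end{equation}
Together with (\ref{A}) and (\ref{flux}), this proves the assertions of Result 1 about $T$.

\subsection{Complex frequency spectrum}

The relation $\nu=Z/\kappa$ can be inverted for large $\nu$. It gives a function analytic in
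$\nu^{-2}$ and real on the real axis,
\begin{equation}
\omega(\nu)=\mu-\frac{M^2\mu^3}{2\nu^2}+O(\nu^{-4}).
\label{omnu}
\end{equation}
In the sector $|\arg\nu|<\pi/20$, for $|\nu|$ large, (\ref{A}) and (\ref{nonzero}) allow us to
define an analytic function $\delta(\nu)$ by
\begin{equation}
e^{-2\pi i\delta(\nu)}=-i\,\frac{A_+}{A_-},\qquad \delta(\nu)=\delta+O(1/\nu).
\end{equation}
For real $\nu$, (\ref{flux}) gives $4\pi\,\im\delta(\nu)=\ln[1-T(\omega(\nu))]$. The condition
(\ref{quant}) now reads $\nu=n+\delta(\nu)$ with $n$ an integer. By Rouch\'e's theorem, for
each large $n$ it has exactly one root $\nu_n$ with $|\nu_n-n-\delta|<1/4$, and
$\nu_n=n+\delta+O(1/n)$. Substitution in (\ref{omnu}) proves (\ref{spec}).

The sign of $\im\omega_n$ needs more care when $\mu=\omega_c$, since $\im\delta$ then vanishes.
Cauchy's estimate gives $\delta'(\nu)=O(\nu^{-2})$ near the real axis, so that
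\begin{equation}
\im\nu_n=\im\delta(\re\nu_n)+O(n^{-2})\,|\im\nu_n| .
\end{equation}
With $\tilde\omega_n=\omega(\re\nu_n)$, we obtain a formula whose error is relative:
\begin{equation}
\im\omega_n=\frac{M^2\mu^3}{4\pi n^3}\,\ln\big[1-T(\tilde\omega_n)\big]\,\big(1+O(1/n)\big).
\label{width}
\end{equation}
By (\ref{flux}), the right-hand side has the sign of $\omega_c-\tilde\omega_n$. Since
$\tilde\omega_n$ tends to $\mu$ from below, this sign is positive for $\mu\leq\omega_c$ and, for
large $n$, negative for $\mu>\omega_c$. This completes the proof of Result 1. The rates
are of order $n^{-3}$, except at $\mu=\omega_c$, where they are of order $n^{-5}$.

\subsection{Qualitative features and comparison with the WKB picture}

On a Schwarzschild background $0<T<1$ for all $\mu$ and $\ell$. The masses $\mu_\pm$ of
\cite{GB} describe the shape of the potential and the levels below the top of its
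barrier, but they do not limit the exact spectrum. Even for $\mu>\mu_+$, where the
potential is monotonic, part of the wave is reflected, and this is enough to sustain
infinitely many states.

Equation (\ref{width}) has a simple reading. The $n$th state has the Kepler period
$2\pi n^3/M^2\mu^3$, and its intensity is multiplied by $1-T$ once per orbit. Conversely,
the bound states determine the threshold greybody factor:
\begin{equation}
1-T=\lim_{n\to\infty}\exp\frac{4\pi\,\im\omega_n}{\re(\omega_{n+1}-\omega_n)} .
\end{equation}
This is the black hole version of Seaton's relation between quantum defects and
scattering data \cite{Seaton}, and of the Moldauer--Simonius relation of nuclear physics
\cite{MS}. As a check, take $a=\ell=0$ and $M\mu\ll1$. Unruh's cross section \cite{Unruh}
corresponds to $T\simeq32\pi(M\mu)^3$. Then (\ref{width}) gives
$\im\omega_n\simeq-8M^5\mu^6/n^3$, which is the known small-coupling rate \cite{BCST}.

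\section{Consequences for the stability of rotating black holes}

\subsection{Growing states for every mass}

If $a>0$ and $\mu>0$, one can always choose $m$ with $m\Omega>\mu$. Result 1 then gives
infinitely many growing states, also for $a=M$.

The argument extends to a field of charge $q$ around a Kerr--Newman hole of charge $Q$,
with $a^2+Q^2\leq M^2$. Equation (\ref{rad}) keeps its form (see, {\it e.g.}, \cite{FN}), with
$\Delta\to\Delta+Q^2$ and $K\to K-qQr$. The constants of Section II become
\begin{equation}
\omega_c=\frac{am+qQr_+}{r_+^2+a^2},\qquad Z=M(2\omega^2-\mu^2)-qQ\omega,\qquad
k_1=2M\mu-qQ,\qquad b=2\mu(M\mu-qQ).
\end{equation}
The proof used only that $Z$ is analytic, real for real $\omega$ and positive at threshold,
that $k_1$ and $c_0$ are real, and that $b>0$. Result 1 therefore holds whenever $qQ<M\mu$,
with $M^2\mu^3$ replaced by $\mu(M\mu-qQ)^2$ and ``$a=M$'' by ``$d=0$''. Complex conjugation of
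$\Phi$ reverses $q$ and preserves growth, so we may assume $qQ\leq0$. Taking $m$ so large
that $\omega_c>\mu$, we obtain the following.

\medskip\noindent{\bf Result 2.} {\it On every Kerr or Kerr--Newman black hole with $a\neq0$,
extremal or not, the Klein--Gordon equation with any mass $\mu>0$ and any charge has
infinitely many exponentially growing modes of finite energy.}

\subsection{Number of growing states}

We return to a Kerr hole with $0<a<M$ and fix $m\geq1$. Negative $m$ follow from the
symmetry $(\omega,m)\to(-\bar\omega,-m)$. A \emph{cloud} is a bound state with $\omega=\omega_c$.
As recalled below, the masses for which a cloud exists form a sequence
\begin{equation}
\mu_1\geq\mu_2\geq\dots\longrightarrow\omega_c,\qquad \mu_j>\omega_c,
\end{equation}
where all partial waves are included and masses are repeated according to multiplicity.

\medskip\noindent{\bf Result 3.} {\it For $\mu>\omega_c$, the number of growing states with
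azimuthal number $m$ is exactly the number of $j$ such that $\mu_j>\mu$. States are
counted with their algebraic multiplicity as eigenvalues of the generator $H$ defined in
(\ref{H}). Together with Result 1, this shows that a massive field has a growing state
with azimuthal number $m$ if and only if $\mu<\mu_1$.}
\medskip

The idea is that each negative direction of the energy in the corotating frame produces
one growing state, as in the Kelvin--Tait--Chetaev theorem of mechanics. This energy was
used for anti-de Sitter black holes in \cite{GHIW}, and indefinite-metric methods for the
Klein--Gordon equation are developed in \cite{LNT}.

\paragraph{The corotating energy.}
With $\omega=\omega_c+\sigma$, we have $P(\omega)=P(\omega_c)-2\sigma B-\sigma^2w$, where
\begin{equation}
w=\frac{(r^2+a^2)^2}{\Delta}-a^2\sin^2\theta,\qquad
B=\omega_c\frac{(r+r_+)(r^2+a^2)}{r-r_-}-a^2\omega_c\sin^2\theta+am .
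\end{equation}
One has $w\geq r^2$ and $|B|\leq Cw$. The function $G_c=G_{\omega_c}$ is smooth up to $r_+$, and
$G_c=2M\omega_c^2r+O(1)$ at infinity.

All integrals below use the measure $\sin\theta\,dr\,d\theta\,d\varphi$. Test functions are
smooth, compactly supported in $r>r_+$, and proportional to $e^{im\varphi}$. Let $\mathcal L$
and $\mathcal V$ be their completions for the norms
\begin{equation}
\|v\|_{\mathcal L}^2=\int w|v|^2,\qquad
\|u\|_{\mathcal V}^2=\int\Delta|\partial_ru|^2+|\nabla_Su|^2+(\mu^2-\omega_c^2)\rho^2|u|^2 .
\end{equation}
Cutting off over a long interval of the tortoise coordinate shows that $\mathcal V$ contains
the clouds, and that test functions are dense in $\mathcal V\cap\mathcal L$. The quadratic form
of $P(\omega_c)$ and the energy on $\mathcal E=\mathcal V\oplus\mathcal L$ are
\begin{equation}
U(u)=\|u\|^2_{\mathcal V}-\int G_c|u|^2,\qquad E(u,v)=U(u)+\|v\|_{\mathcal L}^2 .
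\end{equation}

The term containing $G_c$ is compact on $\mathcal V$. At infinity this follows from
$G_c/\rho^2\to0$. Near the horizon, with $r-r_+=z^2$, the norm of $\mathcal V$ is equivalent to
the $H^1$ norm on the product of $S^2$ with a disc of radial coordinate $z$, and Rellich's
theorem applies. So $U$ is represented by the identity minus a compact operator. It has
a finite number $N$ of negative directions and a finite-dimensional kernel.

Next, $U=U_0+\mu^2\int\rho^2|u|^2$ with $U_0$ independent of $\mu$. Since $N$ is finite for
every $\mu>\omega_c$, the operator of $U_0$ in $L^2(\rho^2)$ has discrete spectrum below
$-\omega_c^2$. Call its eigenvalues $-\mu_j^2$. After separation of variables the
eigenfunctions are exactly the clouds, because the logarithmic solution at $r_+$ has
infinite norm. By the min-max principle,
\begin{equation}
N=\#\{j:\mu_j>\mu\}.
\label{N}
\end{equation}
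There are infinitely many $\mu_j$. Indeed, for a bump function $\chi$ supported in $(1,2)$,
the function $Y_{mm}\,\chi(r/L)$ gives $U\leq CL-cL^2$ at $\mu=\omega_c$, and one can take
infinitely many such functions with disjoint supports.

\paragraph{The generator.}
Let $D$ be the identity map from $\mathcal L$ to $\mathcal V$, with domain
$\mathcal V\cap\mathcal L$. It is closed and densely defined, so $(u,v)\mapsto(Dv,D^*u)$ is
self-adjoint on the Hilbert space $\mathcal E$. The operator
\begin{equation}
H(u,v)=\Big(Dv,\ D^*u-\frac{G_c}{w}u-\frac{2B}{w}v\Big)
\label{H}
\end{equation}
is a bounded perturbation of it, so $\pm i\Lambda$ is in its resolvent set for large $\Lambda$.
For $\Phi=e^{-i\omega_ct}u(t)$ and $v=i\partial_tu$, the field equation is
$i\partial_t(u,v)=H(u,v)$. For the sesquilinear form of $E$, we find
\begin{equation}
E\big(H(u,v),(u',v')\big)=U(v,u')+U(u,v')-2\int Bv\,\overline{v'},
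\end{equation}
so $H$ is symmetric for $E$. For $\sigma\neq0$, its eigenvectors are the pairs $(u,\sigma u)$
with $u\in\mathcal V\cap\mathcal L$ and $P(\omega_c+\sigma)u=0$.

The eigenvalues with $\im\sigma>0$ are exactly the growing bound states. A growing bound
state vanishes like a power of $r-r_+$ and decays exponentially at infinity, so it lies
in $\mathcal V\cap\mathcal L$. Conversely, let $(u,\sigma u)$ be an eigenvector. The angular
operator $\mathcal A$ is a bounded perturbation of a self-adjoint operator with compact
resolvent and simple eigenvalues whose gaps tend to infinity. Its finite-rank spectral
projections are therefore complete (\cite{Kato}, Theorem V.4.15a). Apply to $u$ a
projection which does not annihilate it, and then the highest power of
$\mathcal A-\lambda$ which does not annihilate the result. These operators commute with
$P(\omega)$, so we obtain a nonzero separated solution in $\mathcal L$. Square integrability
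then selects $R_H$ at the horizon and $y_0$ at infinity.

At a real frequency, on the other hand, no nonzero solution of (\ref{P}) lies in
$\mathcal L$. Each of its spheroidal components behaves near $x=r-r_+=0$ as a combination of
$x^{\pm iK_+/d}$, or of $1$ and $\ln x$ if $K_+=0$. No nontrivial combination is square
integrable for the measure $dx/x$.

\paragraph{The count.}
The space $\mathcal N=\ker U\oplus\{0\}$ is both the kernel of $H$ and the null space of $E$.
The quotient $\mathcal E/\mathcal N$, equipped with $E$, is a Pontryagin space with $N$ negative
squares. The operator $\hat H$ induced by $H$ is densely defined and symmetric, and it has
$\pm i\Lambda$ in its resolvent set. It is therefore self-adjoint in this space.

For $\sigma\neq0$, the root spaces of $H$ and $\hat H$ are isomorphic. Indeed, if
$(H-\sigma)^kX=Y\in\mathcal N$, then $X-(-\sigma)^{-k}Y$ is a root vector of $H$, and no nonzero
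root vector lies in $\mathcal N$. So $\hat H$ has no nonzero real eigenvalue. Zero is not an
eigenvalue either. If $H(u,v)\in\mathcal N$, then $v$ solves $P(\omega_c)v=0$ and lies in
$\mathcal L$, hence $v=0$. The second component of (\ref{H}) then gives $u\in\ker U$.

Pontryagin's theorem \cite{Pont} states that a self-adjoint operator in a Pontryagin space
with $N$ negative squares has an $N$-dimensional invariant subspace, contained in its
domain, on which all eigenvalues satisfy $\im\sigma\geq0$. None of them is real here, so
there are at least $N$ growing states. Conversely, root vectors for $\sigma$ and $\sigma'$ are
$E$-orthogonal when $\sigma\neq\bar\sigma'$. The form $E$ thus vanishes identically on the span
of the root vectors with $\im\sigma>0$, and such a subspace has dimension at most $N$. There
are therefore exactly $N$ growing states. With (\ref{N}), this proves Result 3.

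\subsection{Critical masses}

Table \ref{tab} summarizes the outcome. The whole interval $(0,\mu_1)$ is unstable and
$\mu_1>m\Omega$, which contains the conjecture of \cite{SR}. For $\mu>\mu_1$, the conserved
energy $E$ is equivalent to the squared norm of $\mathcal E$. All solutions in $\mathcal E$ then
stay bounded, so $\mu_1$ is the optimal replacement for the bound of \cite{Beyer}.

\begin{table}[ht]
\begin{center}
\begin{tabular}{c||c}
mass of the field & number of growing states\\ \hline\hline
$0<\mu\leq m\Omega$ & infinite\\
$\mu_{j+1}\leq\mu<\mu_j$ & exactly $j$\\
$\mu\geq\mu_1$ & none
\end{tabular}
\end{center}
\caption{Growing states with azimuthal number $m\geq1$ on a Kerr hole with $0<a<M$.}
\label{tab}
\end{table}

Known facts about clouds now become statements about all growing states. The terms of $U$
without $r$ or $\theta$ derivatives form the potential
\begin{equation}
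\Big(\frac m{\sin\theta}-a\omega_c\sin\theta\Big)^2+\mu^2\rho^2
-\omega_c^2\frac{(r-r_+)(r+r_+)^2}{r-r_-}\ \geq\
r^2\Big[\mu^2-\omega_c^2\Big(1+\frac{(1+\gamma)(z-1/\gamma)}{z(z-\gamma)}\Big)\Big],
\end{equation}
where now $z=r/r_+$ and $\gamma=r_-/r_+$. Equality holds on the equator. Maximizing over $z$
gives
\begin{equation}
m\Omega<\mu_1\leq\mathcal F\,m\Omega,\qquad
\mathcal F^2=1+\frac{\gamma(1+\gamma)}{\big(1+\sqrt{1-\gamma^2}\big)^2}.
\end{equation}
This is Hod's bound \cite{Hod16}, and Result 3 supplies the step from clouds to growing
states which was assumed there. For a fixed ratio $\mu/\omega_c<\mathcal F$, a fixed bump near
the equatorial maximum gives $U\leq C-cm^2$. Hence $\mu_1/m\Omega\to\mathcal F$ as $m\to\infty$.
Clouds and their thresholds are also studied in \cite{Hod17,thr}, and we claim no novelty
for the properties of the clouds themselves.

\section{Conclusion}

A massive scalar field has infinitely many bound states in every partial wave around a
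Schwarzschild or subextremal Kerr black hole, with or without a potential well. Their
widths are governed by the greybody factor at threshold. Any nonzero rotation makes
infinitely many of them grow, whatever the mass of the field. For subextremal Kerr holes,
the number of growing states at each $m$ is the number of clouds of larger mass.

The error terms in Result 1 are not uniform in $\mu$, $\ell$ and $m$, and we have given no
lower bound on the fastest growth rate. For heavy fields this rate is expected to be
exponentially small \cite{ZE}, so instability need not imply an observable effect. The
exact count has not been carried out for extremal or charged holes. Fields with spin and
the backreaction on the geometry also remain to be treated.

\begin{thebibliography}{99}
\bibitem{GB} J. Grain and A. Barrau, arXiv:hep-th/0701265.
\bibitem{DDR} T. Damour, N. Deruelle and R. Ruffini, Lett. Nuovo Cimento {\bf 15}, 257 (1976).
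\bibitem{ZE} T. Zouros and D. Eardley, Ann. Phys. {\bf 118}, 139 (1979).
\bibitem{Det} S. Detweiler, Phys. Rev. D {\bf 22}, 2323 (1980).
\bibitem{Dolan} S. Dolan, Phys. Rev. D {\bf 76}, 084001 (2007).
\bibitem{Hod15} S. Hod, Phys. Lett. B {\bf 749}, 167 (2015).
\bibitem{BCST} D. Baumann, H. S. Chia, J. Stout and L. ter Haar, arXiv:1908.10370.
\bibitem{Pachon} L. A. Pach\'on, arXiv:2604.26287.
\bibitem{SRV} Y. Shlapentokh-Rothman and M. Van de Moortel, arXiv:2401.00048.
\bibitem{PSV} F. Pasqualotto, Y. Shlapentokh-Rothman and M. Van de Moortel, arXiv:2303.17767.
\bibitem{KT} H. Koyama and A. Tomimatsu, Phys. Rev. D {\bf 64}, 044014 (2001).
\bibitem{SR} Y. Shlapentokh-Rothman, Commun. Math. Phys. {\bf 329}, 859 (2014), arXiv:1302.3448.
\bibitem{Hod12} S. Hod, Phys. Rev. D {\bf 86}, 104026 (2012).
\bibitem{HR} C. Herdeiro and E. Radu, Phys. Rev. Lett. {\bf 112}, 221101 (2014).
\bibitem{Beyer} H. Beyer, J. Math. Phys. {\bf 52}, 102502 (2011).
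\bibitem{Hod16} S. Hod, arXiv:1606.02306.
\bibitem{Olver} F. W. J. Olver, {\it Asymptotics and Special Functions} (Academic Press, 1974).
\bibitem{Whiting} B. Whiting, J. Math. Phys. {\bf 30}, 1301 (1989).
\bibitem{SR2} Y. Shlapentokh-Rothman, arXiv:1302.6902.
\bibitem{TdC} R. Teixeira da Costa, Commun. Math. Phys. {\bf 378}, 705 (2020).
\bibitem{Seaton} M. J. Seaton, Rep. Prog. Phys. {\bf 46}, 167 (1983).
\bibitem{MS} P. A. Moldauer, Phys. Rev. {\bf 157}, 907 (1967);
M. Simonius, Phys. Lett. B {\bf 52}, 279 (1974).
\bibitem{Unruh} W. G. Unruh, Phys. Rev. D {\bf 14}, 3251 (1976).
\bibitem{FN} H. Furuhashi and Y. Nambu, Prog. Theor. Phys. {\bf 112}, 983 (2004).
\bibitem{GHIW} S. Green, S. Hollands, A. Ishibashi and R. Wald,
Class. Quantum Grav. {\bf 33}, 125022 (2016).
\bibitem{LNT} H. Langer, B. Najman and C. Tretter, Commun. Math. Phys. {\bf 267}, 159 (2006).
\bibitem{Kato} T. Kato, {\it Perturbation Theory for Linear Operators}, 2nd ed. (Springer, 1976).
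\bibitem{Pont} L. S. Pontryagin, Izv. Akad. Nauk SSSR Ser. Mat. {\bf 8}, 243 (1944);
I. S. Iohvidov, M. G. Krein and H. Langer, {\it Introduction to the Spectral Theory of
Operators in Spaces with an Indefinite Metric} (Akademie-Verlag, 1982).
\bibitem{Hod17} S. Hod, JHEP {\bf 01} (2017) 030.
\bibitem{thr} {\it Distinct thresholds for exterior wells and synchronized scalar clouds on
Kerr}, arXiv:2612.12158.
\end{thebibliography}

\end{document}
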